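\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Maximal thin monodromy in ${\rm Sp}(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the seven thin hypergeometric groups of Brav and Thomas are maximal: a discrete subgroup of $\Sp(4,\RR)$ containing one of them either lies in an explicit finite extension of it or is commensurable with $\Sp(4,\ZZ)$. In particular, if $\Gamma$ is the monodromy group of the mirror quintic, then $\Gamma$ and any element of $\Sp(4,\ZZ)$ outside $\pm\Gamma$ generate a subgroup of finite index. For the parameters $(\frac12,\dots,\frac12)$ we prove thinness and maximality in every even degree $n\ge4$.
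\end{abstract}

\maketitle

\section{Introduction}

A Zariski dense subgroup of infinite index in an arithmetic group is called `thin' (\cite{sarnak}). Brav--Thomas (\cite{bt}) proved that seven of the fourteen hypergeometric groups in $\Sp(4,\ZZ)$ with a maximally unipotent generator are virtually free, and hence thin. The remaining seven are arithmetic (\cite{sv,singh}). Since then the method has been extended to other parameters (\cite{ff,bdnthin}), the classification has been completed in degrees $4$ and $6$ (\cite{bdnthin,bdn,rttw}), and Filip (\cite{filip}) has shown that the seven thin groups are relatively Anosov.

These results leave open which groups lie between a thin monodromy group and the lattice around it. In the present paper we answer this for the seven groups, and we determine their discrete overgroups in $\Sp(4,\RR)$ as well.

The groups in question are generated by matrices $R=TU$, where $T$ is a transvection and $U$ is maximally unipotent. Such a group is determined up to conjugacy by the eigenvalues $\exp(2\pi i a_j)$ of $R$, and we label it by the $a_j$. The examples below are Zariski dense in the symplectic group by Beukers--Heckman (\cite{bh}, Th.~6.5). We write $\pm\Gamma$ for the group generated by $\Gamma$ and $-I$. The seven groups are listed in the table at the end of this section.

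\begin{theorem}\label{main}
Let $\Gamma\subset\Sp(4,\ZZ)$ be one of the seven groups. Every discrete subgroup of $\Sp(4,\RR)$ that contains $\Gamma$ is either commensurable with $\Sp(4,\ZZ)$ or contained in one group $\hat\Gamma$. We have $\hat\Gamma=\pm\Gamma$, except in the case $(\frac12,\frac12,\frac12,\frac12)$, where $[\hat\Gamma:\pm\Gamma]=2$.
\end{theorem}

A Zariski dense subgroup of $\Sp(4,\RR)$ is discrete or dense. So adjoining to $\Gamma$ a single matrix outside $\hat\Gamma$ gives either a dense subgroup or a group commensurable with $\Sp(4,\ZZ)$. In particular, no ping-pong construction can enlarge $\hat\Gamma$.

The phenomenon is not special to degree $4$.

\begin{theorem}\label{alln}
Let $n\ge4$ be even and let $\Gamma_n\subset\Sp(n,\ZZ)$ be the group with parameters $(\frac12,\dots,\frac12)$. Then $\Gamma_n\cong\ZZ\ast\ZZ$ is thin. It has finite index in a group $\hat\Gamma_n$ such that every discrete subgroup of $\Sp(n,\RR)$ containing $\Gamma_n$ is commensurable with $\Sp(n,\ZZ)$ or contained in $\hat\Gamma_n$.
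\end{theorem}

For $n=4$ and $n=6$, thinness of $\Gamma_n$ is in \cite{bt} and \cite{bdnthin}.

Margulis--Soifer (\cite{ms}; see \cite{gm}, Question 7.1) asked whether a maximal subgroup of infinite index in ${\rm SL}(n,\ZZ)$ can be finitely generated. We obtain such subgroups in symplectic lattices.

\begin{corollary}
For every even $n\ge4$, some finite index subgroup of $\Sp(n,\ZZ)$ has a maximal subgroup of infinite index that is finitely generated and virtually free. For $n=4$ an example is $\pm\Gamma$, where $\Gamma$ is the monodromy group of the mirror quintic.
\end{corollary}

To see this, let $G$ be the intersection of all finite index subgroups of $\Sp(n,\ZZ)$ containing $H=\hat\Gamma_n\cap\Sp(n,\ZZ)$, or $H=\pm\Gamma$. By strong approximation (\cite{mvw}) and the congruence subgroup property (\cite{bms}), $G$ has finite index. A subgroup of $G$ strictly containing $H$ has finite index by the theorems, so it equals $G$.

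The proof starts from the observation that the limit curve of $\Gamma$ meets every hyperplane. Canary--Tsouvalas (\cite{ct}, Prop.~8.1) argued in a similar way that Hitchin groups in even dimension have no Anosov overgroups of infinite index. Here the overgroup is only discrete, and the intersection gives only pairs of transvections with \emph{nearly} orthogonal axes. Most of the work goes into showing that this forces \emph{exactly} orthogonal axes. These give a lattice, by a version for discrete groups of the criterion of Singh--Venkataramana (\cite{sv}) and Bajpai--Dona--Nitsche (\cite{bdn}).

The passage from nearly to exactly orthogonal rests on showing that an exceptional set has dimension zero, in the spirit of Einsiedler--Katok--Lindenstrauss (\cite{ekl}). We do this by raising dimension with projections, a strategy of Bourgain--Furman--Lindenstrauss--Mozes (\cite{bflm}) and B\'enard--He (\cite{behe}). The projection estimate combines Kaufman's argument (\cite{kaufman}) with the local entropy averages of Hochman--Shmerkin (\cite{hs}).

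In the table, $d$ and $k$ are the integers used in \cite{bt}, and $m$ is the order of $R$ modulo $\pm I$.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|} \hline
$(a_1,a_2,a_3,a_4)$ & $d$ & $k$ & $m$ & $[\hat\Gamma:\pm\Gamma]$\\ \hline
$(\frac15,\frac25,\frac35,\frac45)$ & 5 & 5 & 5 & 1\\ \hline
$(\frac18,\frac38,\frac58,\frac78)$ & 2 & 4 & 4 & 1\\ \hline
$(\frac1{12},\frac5{12},\frac7{12},\frac{11}{12})$ & 1 & 4 & 6 & 1\\ \hline
$(\frac12,\frac12,\frac12,\frac12)$ & 16 & 8 & $\infty$ & 2\\ \hline
$(\frac13,\frac12,\frac12,\frac23)$ & 12 & 7 & $\infty$ & 1\\ \hline
$(\frac14,\frac12,\frac12,\frac34)$ & 8 & 6 & $\infty$ & 1\\ \hline
$(\frac16,\frac12,\frac12,\frac56)$ & 4 & 5 & $\infty$ & 1\\ \hline
\end{tabular}
\end{center}

\section{Transvections}

Let $V=\RR^n$, with $n\ge4$ even, carry a Euclidean norm and a symplectic form that is integral on $\ZZ^n$. Put
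$$T_x^t(y)=y+t\ip yx x,\qquad T_x=T_x^1.$$
We call $x\ne0$ an \emph{axis} of a group that contains $T_x^t$ for some $t\neq0$.

We begin with the $2$-dimensional case. If $\ip xy\neq0$, then $T_x$ and $T_y$ lie in a copy of ${\rm SL}(2,\RR)$. If they generate a discrete group, Shimizu's lemma (\cite{shimizu}) gives $|\ip xy|\ge1$.

For orthogonal axes we use the following theorem of Oh (\cite{oh}) and Benoist--Miquel (\cite{bm}, Th.~1.1). A discrete Zariski dense subgroup of $\Sp(n,\RR)$ that contains a lattice of the unipotent radical of a proper parabolic subgroup is a non-cocompact arithmetic lattice.

\begin{lemma}\label{orth}
A discrete Zariski dense subgroup $G\subset\Sp(n,\RR)$ with two linearly independent orthogonal axes is a non-cocompact arithmetic lattice.
\end{lemma}

\begin{proof}
For $r\ne0$ let $N_r$ be the unipotent radical of the stabiliser of $\RR r$. This is a Heisenberg group with centre $\{T_r^t\}$ and abelianisation $r^\perp/r$.

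Let $x,y$ be independent orthogonal axes, and let $z$ be an axis orthogonal to neither. Scale them so that $T_x,T_y,T_z\in G$, and write $x=r+\beta y$ with $r\perp z$. For integers $a,b$ we have
$$\ip{z}{T_x^aT_y^bz}=(a\beta^2+b)\ip zy^2 .$$
By Shimizu's lemma these numbers are zero or at least $1$ in absolute value, so $\beta^2\in\QQ$. Take $a\ne0$ and $a\beta^2+b=0$. Then $T_x^aT_y^b$ lies in $N_r$, with image a non-zero multiple of $y$ in $r^\perp/r$. Its commutator with its conjugate by $T_z$ is a non-trivial transvection along $r$. Thus $r$ is an axis.

Now fix an axis $r$. Apply the last paragraph to $\gamma x,\gamma y,r$ for generic $\gamma\in G$. By Zariski density, the resulting axes span $r^\perp$. Let $y'\in r^\perp\setminus\RR r$ be an axis. By the last paragraph, the plane spanned by $r,y'$ contains an axis $x'$ parallel to neither. Choose an axis $z'\in r^\perp$ not orthogonal to $y'$. The triple $x',y',z'$ gives an element of $G\cap N_r$ with image a non-zero multiple of $y'$.

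So the image of $G\cap N_r$ spans $r^\perp/r$. Hence this discrete group is Zariski dense in $N_r$, and is a lattice there (\cite{rag}, Th.~2.1).
\end{proof}

From now on, $\Gamma\subset\Sp(n,\ZZ)$ is Zariski dense and contains $T_v$, with $v\in\ZZ^n$ non-zero. Also $\Gamma'\supset\Gamma$ is a discrete subgroup of $\Sp(n,\RR)$ that is \emph{not} commensurable with $\Sp(n,\ZZ)$.

A $\QQ$-form of $\Sp(n,\RR)$ is determined by a Zariski dense set of its rational points. So $\Gamma'$ is not a non-cocompact arithmetic lattice, and Lemma \ref{orth} shows that it has no independent orthogonal axes. Put $\Delta=\pm\Gamma'v$. Parallel vectors in $\Delta$ agree up to sign, since otherwise transvections in $\Gamma'$ would accumulate at $I$. Therefore
\begin{equation}\label{sep}
|\ip xy|\ge1\qquad\text{for all } x\ne\pm y\text{ in }\Delta .
\end{equation}
Write $|x|_v$ for the distance from $x$ to $\RR v$. The next two sections prove the following.

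\begin{proposition}\label{trans}
For every $\eps>0$, all $x\in\Delta$ with $|x|_v$ sufficiently large satisfy $|\ip xv|\ge|x|_v^{1-\eps}$.
\end{proposition}

Call $\Gamma$ \emph{encircling} if there are finitely many lines in $V$, each with infinite stabiliser in $\Gamma$, such that every non-zero $y\in V$ satisfies one of the following.
\begin{itemize}
\item[(a)] Some $\gamma y$, $\gamma\in\Gamma$, lies on one of these lines.
\item[(b)] $\inf_{\gamma\in\Gamma}|\gamma y|=0$.
\item[(c)] There are $\eps>0$ and $x_j\in\Gamma v$ with $|x_j|\to\infty$ and $|\ip y{x_j}|\le|x_j|^{1-\eps}$, such that the lines $\RR x_j$ converge to a line other than $\RR y$.
\end{itemize}
Let $\Lambda$ be the closure of the image of $\Gamma v$ in $\PP(V)$, and let $\hat\Gamma$ be the stabiliser of $\Lambda$ in $\Sp(n,\RR)$.

\begin{theorem}\label{general}
If $\Gamma$ is encircling and $\Lambda\ne\PP(V)$, then $[\hat\Gamma:\Gamma]<\infty$, and every discrete group containing $\Gamma$ is contained in $\hat\Gamma$ or commensurable with $\Sp(n,\ZZ)$.
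\end{theorem}

\begin{proof}
Take $\Gamma'$ as above, $\gamma\in\Gamma'$, and $y=\gamma^{-1}v$. Since $T_y\in\Gamma'$, discreteness excludes (b). In case (c) the vectors $\gamma x_j\in\Delta$ have $|\gamma x_j|_v\asymp|x_j|$, and they contradict Proposition \ref{trans}. So (a) holds. The $\Gamma'$-orbit of $\RR v$ is therefore a finite union of $\Gamma$-orbits with infinite stabilisers.

Let $G$ be the stabiliser of $\RR v$ in $\Gamma'$, and let $u\in\Gamma v$, $u\neq\pm v$. On $Gu$ the function $|\ip\cdot v|$ is constant, so $|\cdot|_v$ is bounded by Proposition \ref{trans}. Thus $Gu$ is bounded modulo the central subgroup $\langle T_v\rangle$, and by \eqref{sep} it is finite modulo $\langle T_v\rangle$. Letting $u$ run over a basis, we see that a finite index subgroup of $G$ consists of transvections along $v$. So $G$ is virtually cyclic, and its infinite subgroups have finite index. It follows that $[\Gamma':\Gamma]<\infty$.

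Each vector of $\Gamma'v$ is then an axis of $\Gamma$. Every axis $y$ of $\Gamma$ lies in $\Lambda$, being a projective limit of vectors $T_y^tu$ with $u\in\Gamma v$. Hence $\Gamma'\subset\hat\Gamma$.

Finally, $\hat\Gamma$ is a proper closed Zariski dense subgroup, so it is discrete. It has an orbit that is not dense in $\PP(V)$, so it is not commensurable with $\Sp(n,\ZZ)$. We may thus take $\Gamma'=\hat\Gamma$.
\end{proof}

\section{Shears of the plane}

Three transvections will act on a plane by the following maps. Fix an integer $N\ge10$, and for non-zero $k\in N\ZZ$ put
$$F_k(a,b)=(b,\,1-a+(k-1)b),\qquad G_k(a,b)=(b,\,a+kb).$$
A \emph{word} is a finite, possibly empty, sequence of these maps. It is \emph{bounded at} $p$ if $p$ and its successive images lie in $[-3,3]^2$.

For $K$ large and $0<E<\frac1{10}$, let $W_E$ be the set of $p\in[-K^{E-1},K^{E-1}]^2$ such that no word of length at most $E^{-1}\log^2K$, bounded at $p$, takes $p$ into the strip $|b|\le1/K$. Note that $|b|>1/K$ on $W_E$, and that $W_E$ increases with $E$. Write $|S|_\delta$ for the number of cells of the $\delta$-grid that meet a set $S$.

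\begin{proposition}\label{small}
For every $\eta>0$ there are $E>0$ and arbitrarily large $L$ such that $|W_E|_{K^{-L}}\le K^{\eta L}$ for all sufficiently large $K$.
\end{proposition}

We need two lemmas. The first says that for most points the second coordinate can be made much smaller.

\begin{lemma}\label{gain}
There is $\sigma\in(0,1)$, depending only on $N$, with the following property. Let $X$ be large, $t_0\in\RR$, and $I$ an interval of length $O(X^2)$. Then there is a union $\mathcal E$ of $O(X^{4-\sigma})$ intervals of length $X^{-2}$ such that, whenever
$$|a|,|b|\le\tfrac1{100},\qquad 1/b\in I\setminus\mathcal E,\qquad |a/b-t_0|\le X^{-2},$$
some word of length $O(\log X)$, bounded at $(a,b)$, takes $(a,b)$ to a point with second coordinate $O(X^{-\sigma}|b|)$.
\end{lemma}

\begin{proof}
Since the harmonic series diverges, there are a finite set $\mathcal A$ of positive multiples of $N$ and a number $1<s<2$ with $\sum_{k\in\mathcal A}(k+1)^{-s}=1$. Put $\sigma=(s-1)/3$.

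For $k_i\in\mathcal A$, the second coordinate of $G_{k_j}\cdots G_{k_1}(a,b)$ is $\nu a+\mu b$, where $\mu/\nu$ is the continued fraction $[k_1;k_2,\dots,k_j]$ in lowest terms. We have $\mu\le\prod(k_i+1)$, and $d=\mu-\nu$ lies in $[\frac9{10}\mu,\mu]$. Stop each sequence when $\mu$ first exceeds $X$. The weights $\prod(k_i+1)^{-s}$ of the stopped sequences sum to $1$, and each is at most $X^{-s}$. So we get $Z\ge X^s$ distinct coprime pairs $(\mu,d)$, all with $d\asymp X$.

Let $\delta=X^{-1-\sigma}$ and $\psi(\theta)=\max(0,1-\|\theta\|/\delta)$, where $\|\cdot\|$ is the distance to $\ZZ$. Then $\hat\psi(0)=\delta$ and $0\le\hat\psi(h)\le\delta\min(1,(h\delta)^{-2})$. Put
$$f(z)=\sum_{(\mu,d)}\psi\Big(\frac{\mu(z-1)}{Nd}-\frac{t_0}N\Big).$$
Distinct frequencies $h\mu/(Nd)$ differ by $\gg X^{-2}$. The mean value inequality for separated frequencies (\cite{mv}) gives
$$\int_I|f-Z\delta|^2\ll X^2\sum_{h\mu/d=h'\mu'/d'\ne0}\hat\psi(h)\hat\psi(h').$$
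Given $h,\mu,d$, the number $\mu'$ divides $h\mu$, and $d'$ is a multiple of $d/(d,h)$. These two numbers determine $h'$. So there are $O(\tau(h\mu)(d,h))$ choices, where $\tau$ counts divisors. Splitting according to $(d,h)$ and using the divisor bound, we find
$$\sum_{h\neq0}\hat\psi(h)\tau(h\mu)(d,h)\le X^{o(1)}.$$
The integral is therefore at most $X^{2+o(1)}Z\delta$. As $Z\delta\ge X^{2\sigma}$, the zeros of $f$ in $I$ have measure $O(X^{2-\sigma})$. Cut $I$ into intervals of length $X^{-2}$, and let $\mathcal E$ be the union of those on which $f$ vanishes identically.

For $(a,b)$ as in the statement, there are then a pair $(\mu,d)$ and $k\in N\ZZ$ such that
$$b'=\mu(1-b)-d(a-kb)\quad\text{satisfies}\quad|b'|\le3Nd\delta|b|\ll X^{-\sigma}|b|.$$
This forces $k\ne0$. Put $y=a-kb$. Then $F_k(a,b)=(b,1-b-y)$ and $F_{k_1}F_k(a,b)=G_{k_1}(y,1-b-y)$. So the word $G_{k_j}\cdots G_{k_2}F_{k_1}F_k$ produces the second coordinate $b'$.

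To see that this word is bounded at $(a,b)$, write
$$(y,1-b-y)=\frac{1-b}{d}\,(\mu,-\nu)+\frac{b'}d\,(-1,1).$$
Under $G_{k_1},G_{k_2},\dots$ the vector $(\mu,-\nu)$ undergoes Euclid's algorithm, while the coordinates of $(-1,1)$ increase to at most $d$. Both have coordinates bounded by $\mu$ throughout.
\end{proof}

\begin{lemma}\label{proj}
Let $1<\omega<2$ and $A\ge1$, and let $M\ge2$ and $m\geq 1$ be integers. Suppose $S\subset[0,1]^2$ satisfies $|S\cap Q|_{M^{-i}}\le Ar^\omega$ for all $1\le i\le m$, all $1\le r\le M$, and all squares $Q$ of side $rM^{-i}$. Let $\theta_1,\dots,\theta_M\in[0,3]$ be $\frac1{2M}$-separated, and put $\pi_j(\alpha_1,\alpha_2)=\alpha_1+\theta_j\alpha_2$. Then for some $j$,
$$|\pi_jS|_{M^{-m}}\ge(CA\log M)^{-m}\,|S|_{M^{-m}}^{1/\omega},$$
where $C$ depends only on $\omega$.
\end{lemma}

\begin{proof}
For a random point of $S$, let $Q_i$ be its $M^{-i}$-cell, and let $I_{ij}$ be the $M^{-i}$-cell of its image under $\pi_j$. We claim that the Shannon entropies satisfy
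\begin{equation}\label{onescale}
\frac1M\sum_jH(I_{ij}\mid Q_{i-1})\ge\frac1\omega H(Q_i\mid Q_{i-1})-\log(CA\log M).
\end{equation}

Fix $Q_{i-1}$, and suppose first that $Q_i$ takes $P$ values, with probabilities within a factor $2$ of each other. Two cells at distance $rM^{-i}$, $r\geq1$, have projections meeting a common cell for a proportion $O(1/r)$ of the $j$. So the probability that two independent copies of $I_{ij}$ agree, averaged over $j$, is
$$\ll P^{-1}\sum_{r\text{ dyadic}}\min(P,Ar^\omega)/r\ll AP^{-1/\omega}.$$
Entropy is at least minus the logarithm of this collision probability, so Jensen's inequality gives the claim in this case. In general, condition on the dyadic size of the probability of $Q_i$. There are $O(\log M)$ sizes above $M^{-3}$, and the remaining cells contribute $O(1)$ to the entropy. This proves \eqref{onescale}.

Now choose the point uniformly from a set of representatives of the $M^{-m}$-cells meeting $S$. Since $Q_{i-1}$ determines $I_{i-1,j}$ up to $O(1)$ choices,
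$$H(I_{mj})\ge\sum_iH(I_{ij}\mid I_{i-1,j})\ge\sum_i\big(H(I_{ij}\mid Q_{i-1})-O(1)\big).$$
Average over $j$ and sum \eqref{onescale} over $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Fix $E,\lambda$ with $0<2E<\lambda<\frac1{20}$ and $1/\lambda\in\ZZ$, and an even integer $L\ge3/E$. Put
$$\rho=K^{-L},\qquad M=\lceil K^\lambda\rceil,\qquad m=L/\lambda,\qquad\omega=2-\sigma/4 .$$
We let $K\to\infty$. Implied constants may depend on $N,E,\lambda,L$, but the exponent in $K^{O(1)}$ is bounded by an absolute constant.

Fix $p_*=(a_*,b_*)\in W_E$. Put $\kappa_*=(a_*-1)/b_*$ and use the coordinates
$$\alpha_1=-a+\kappa_*b,\qquad\alpha_2=NMb .$$
This change of coordinates and its inverse have norm $O(K)$. Let $Q$ be an $\alpha$-square of side $\rho$ containing $p_*$, and let $S=W_E\cap Q$. Cells meeting $S$ are counted in the $\alpha$-coordinates.

\smallskip\noindent\emph{Step 1: words in the $F_k$.}
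The word $F_{k_j}\cdots F_{k_1}$ takes $p=(b_{-1},b_0)$ to $(b_{j-1},b_j)$, where
$$b_i=1-b_{i-2}+\kappa_ib_{i-1},\qquad\kappa_i=k_i-1 .$$
Say that the word has \emph{height} $x$ at $p$ if $|b_i|\asymp x$ for $1\le i\le j$. We always have $x\le K^{-9/10}$, $|b_{-1}|\ll x$, $0<|b_0|\ll x$, and $j$ bounded. Words of height $x$ exist, because $b_i$ can be adjusted in steps of $N|b_{i-1}|$. For such a word,
\begin{equation}\label{kappa}
\kappa_i=-1/b_{i-1}+O(1)\qquad(i\ge2).
\end{equation}

Let $P_i,P_i'$ solve $P_i=\kappa_iP_{i-1}-P_{i-2}$ with $(P_0,P_1)=(0,1)$ and $(P_0',P_1')=(1,0)$, and put $e_i=P_i'/P_i$. The difference of the values of $b_i$ at two points is
\begin{equation}\label{lin}
\partial b_i=P_i\,(\partial\alpha_1+\theta_i\,\partial\alpha_2),\qquad\theta_i=\frac{\kappa_1-\kappa_*+e_i}{NM},
\end{equation}
where $\partial$ denotes the difference. By \eqref{kappa} and the identity $e_{i-1}-e_i=1/(P_iP_{i-1})$, we have
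$$|P_i|\asymp x^{1-i},\qquad |e_i|\ll x,\qquad|e_i-e_{i-1}|\ll x^{2i-3}.$$

\smallskip\noindent\emph{Step 2: non-concentration.}
Let $\rho'=\rho M^{-i}$ with $1\le i\le m$, and let $Q'$ be an $\alpha$-square of side $r\rho'$ with $1\le r\le M$. We claim that
\begin{equation}\label{kt}
|S\cap Q'|_{\rho'}\ll K^{3E}r^\omega .
\end{equation}
Put $X=r^{1/4}$. The claim is trivial if $X^\sigma<K^{3E}$, so assume the contrary.

Write $\rho'X^2=K^{-u}$. Since $u\ge L\geq 3/E$, there is an integer $j+1$ between $u/(1-E)$ and $u/(1-2E)$. Define $x\in[K^{E-1},K^{2E-1}]$ by $x^{j+1}=\rho'X^2$. Take a word of length $j$ and height $x$ at some point of $S\cap Q'$. At that point
$$\kappa_1-\kappa_*=b_1/b_0+O(1)\ll K^{2E}=o(M),$$
so all the slopes in \eqref{lin} are at most $1$ in absolute value.

By \eqref{lin}, $b_j$ varies over $Q'$ by $O(x^2X^2)=o(x)$, and the earlier coordinates vary less. So the word has height $x$ on all of $Q'$. Moreover $1/b_j$ varies by $O(X^2)$, and $b_{j-1}/b_j$ varies by $O(xX^2)\le X^{-2}$.

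Apply Lemma \ref{gain} to the points $(b_{j-1},b_j)$. If $1/b_j\notin\mathcal E$, a further $O(\log K)$ letters reduce the second coordinate to $O(xX^{-\sigma})=o(1/K)$. This cannot happen for a point of $W_E$. Hence $1/b_j\in\mathcal E$ on $S\cap Q'$. Each of the $O(X^{4-\sigma})$ intervals of $\mathcal E$ pulls back to a strip of width $O(x^{j+1}X^{-2})=O(\rho')$, which meets $O(r)$ cells of $Q'$. This gives \eqref{kt}.

\smallskip\noindent\emph{Step 3: projecting.}
Now put $x=M|b_*|$, and let $\ell$ be the largest integer with $x^\ell\ge K\rho$. There are $M$ numbers $\kappa_1\in N\ZZ-1$ with $NM<\kappa_1-\kappa_*\le2NM$. Each gives $b_1=(\kappa_1-\kappa_*)b_*$ at $p_*$, so it extends to a word of length $\ell$ and height $x$ at $p_*$. By \eqref{lin}, these words have height $x$ on all of $Q$. Their slopes $\theta_\ell$ lie in $[0,3]$ and are $\frac1{2M}$-separated.

By \eqref{kt} and Lemma \ref{proj}, for one of these words there is a set $S'\subset S$ on which the values of $\alpha_1+\theta_\ell\alpha_2$ are $\rho^2$-separated, with
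\begin{equation}\label{lower}
\#S'\ge K^{-3Em-1}\,|S|_{\rho^2}^{1/\omega}.
\end{equation}
Since $|\theta_\ell-\theta_{\ell-1}|\le\rho$ and $|\partial\alpha_2|\le\rho$, formula \eqref{lin} gives, for distinct points of $S'$,
\begin{equation}\label{apart}
|\partial b_\ell|\ge\rho K^{-O(1)},\qquad|\partial b_{\ell-1}|\le|\partial b_\ell| .
\end{equation}

\smallskip\noindent\emph{Step 4: folding.}
Let $\ell'$ be least with $x^{\ell'}\le\rho^{1/2}$. For each $p\in S'$ separately, continue the word by $\ell'$ more letters at height $x$. The endpoint has coordinates $O(x)=o(K^{2\lambda-1})$, and the word has bounded length, so the endpoint lies in $W_{2\lambda}$. We count the $p\in S'$ whose endpoints lie in a given $(a,b)$-square of side $x^{\ell'+2}=\rho^{1/2}K^{O(1)}$.

Only $O(1)$ continuations occur. Indeed, the inverse of each letter has Lipschitz constant $O(1/x)$. So once the last $i<\ell'$ letters are known, the point preceding them is known to within $O(x^2)$. By \eqref{kappa}, this leaves $O(1)$ choices for the previous letter.

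If two points have the same continuation, then by \eqref{apart} their endpoints differ by $\gg x^{-\ell'}|\partial b_\ell|\ge\rho^{1/2}K^{-O(1)}$. So the square receives at most $K^{O(1)}$ points, and
\begin{equation}\label{upper}
\#S'\le K^{O(1)}\,|W_{2\lambda}|_{\rho^{1/2}} .
\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
Define
$$f(E,L)=\limsup_{K\to\infty}\log_K\big(1+|W_E|_{K^{-L}}\big),\qquad \beta(E)=\limsup_{L\to\infty}f(E,L)/L\le2 .$$
The set $W_E$ is covered by $K^{O(1)}|W_E|_\rho$ sets of the form $S$, each with its own $p_*$. So \eqref{lower} and \eqref{upper} give
$$f(E,2L)\le f(E,L)+\omega f(2\lambda,L/2)+6EL/\lambda+O(1),$$
with an absolute constant. As $f$ increases with $L$, the restriction to even $L$ is harmless. Dividing by $L$, we obtain
$$\beta(E)\le\tfrac\omega2\,\beta(2\lambda)+6E/\lambda .$$
Let $E\to0$, and then $\lambda\to0$. Since $\omega<2$ depends only on $N$, the limit of $\beta(E)$ as $E\to0$ is zero.
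\end{proof}

\section{Transversality}

We now prove Proposition \ref{trans}. Suppose that, for some $\eps\in(0,1)$, there are $x\in\Delta$ with $Y=|x|_v$ arbitrarily large and $|\ip xv|<Y^{1-\eps}$. We will produce more vectors in $\Delta$ than \eqref{sep} allows. Implied constants do not depend on $x$.

\subsection*{A free group}
Choose $u_1=v,u_2,\dots,u_{2n}$ in $\Gamma v$, any $n$ of which are linearly independent. The integers $c_{ij}=\ip{u_i}{u_j}$, $i\ne j$, are non-zero by \eqref{sep}.

Take small disjoint conical neighbourhoods $O_i$ of $\RR u_i\setminus\{0\}$, and a large multiple $N_0$ of $3$. Every non-trivial power of $T_{u_i}^{N_0}$ maps $O_j$ into $O_i$ for $j\ne i$, and lengthens its vectors. By ping-pong, the $T_{u_i}^{N_0}$ freely generate a group $\mathcal H\subset\Gamma$. We write its elements as reduced products of syllables $T_{u_i}^t$. The \emph{first} syllable is the one applied first.

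\subsection*{Avoiding coincidences}
We may assume that, if $x=\lambda x_0$ with $x_0\in\ZZ^n$, then $\lambda^2\in\QQ$. Suppose instead that $\lambda^2\notin\QQ$. Choose $x'\in\Delta$ with $c=\ip{x'}x=\pm c_{12}$, and put $x_k=T_x^kx'=x'+kcx$. Three consecutive values of $k$ give $|\ip{x_k}v|\ll|\ip xv|$. At most one has $|x_k|_v<Y/2$. At most one spans a rational line, since otherwise $x_k\in\lambda\QQ^n$ and $c\in\lambda^2\QQ$. Replace $x$ by a remaining $x_k$, and $\eps$ by $\eps/2$.

We claim that some non-zero $e\in v^\perp$ is fixed by every $s\in\mathcal H$ with $sx=\pm x$. Note that $s\equiv I\pmod 3$, so $-1$ is not an eigenvalue and $sx=x$.

If $\RR x$ is not rational, the common fixed space of these $s$ is a rational subspace containing $x$. It has dimension at least $2$, so it meets $v^\perp$.

Otherwise $T_{x_0}^{a}\in\Gamma'$ for some integer $a\geq1$. For $u$ among the $u_i$, put $q=\ip u{x_0}\ne0$, and take $b\ge1$ with $s^b\equiv I\pmod{aq^2}$. Then $T_{x_0}^{ak}s^bu$ is orthogonal to $u$ for some integer $k$. By \eqref{sep} it equals $\pm u$, and pairing with $x_0$ shows that the sign is $+$. So a power of $s$ acts trivially on $V/\RR x$, and hence on $x^\perp$. Since $s\equiv I\pmod3$, $s$ itself acts trivially on $x^\perp$. Take $e\in x^\perp\cap v^\perp$. This proves the claim.

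Choose $j_0$ with $|\ip e{u_{j_0}}|\gg|e|$; then $j_0\ne1$. Replace $x$ by $T_v^tx$, with $t\in N_0\ZZ$, so that $|\ip x{u_{j_0}}|\ll Y^{1-\eps}$. This preserves the property of $e$, and now $|x|\asymp Y$.

For $|t|$ larger than a fixed constant, $T_{u_{j_0}}^te$ lies in $O_{j_0}$ and is longer than $e$. So no reduced word with this first syllable fixes $e$. Neither does any non-trivial power of $T_{u_{j_0}}$. If $h\ne h'$ both have first syllables of this large kind, then $h^{-1}h'$ or its inverse is of one of these two types. Hence
\begin{equation}\label{nocoll}
hx\ne\pm h'x .
\end{equation}

\subsection*{Planar coordinates}
For distinct $i,j,l$, the vector
$$r_{ijl}=c_{jl}u_i+c_{li}u_j+c_{ij}u_l$$
is orthogonal to $u_i,u_j,u_l$. So $\ip y{r_{ijl}}$ is unchanged by the three corresponding transvections. When it is non-zero, put
$$p_{ijl}(y)=\frac{\big(c_{jl}\ip y{u_i},\ c_{li}\ip y{u_j}\big)}{\ip y{r_{ijl}}} .$$
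With $k=tc_{ij}c_{jl}/c_{li}$, direct calculation gives
$$p_{jli}(T_{u_j}^ty)=F_k\,p_{ijl}(y),\qquad p_{jil}(T_{u_j}^{-t}y)=G_k\,p_{ijl}(y).$$
Let $N\ge10$ be a common multiple of all the $N_0c_{ij}c_{jl}$. Then every non-empty word in the $F_k,G_k$, applied to $p_{ijl}(y)$, is realised by a reduced word in $\mathcal H$ whose first syllable is a power of $T_{u_j}$. At a letter that starts and ends in $[-3,3]^2$ we have $|kb|\ll1$, so $y$ changes by $O(|\ip y{r_{ijl}}|)$.

Apply Proposition \ref{small} with $\eta=\eps/(20n)$, taking $L\ge50/\eps$, and put $K=Y^{5/L}$. Thus
$$K\le Y^{\eps/10},\qquad|W_E|_{Y^{-5}}\le Y^{\eps/(4n)} .$$

\subsection*{Growth}
A \emph{state} is a reduced word $h$, with last syllable a power of some $T_{u_i}$, together with an index $j\ne i$, such that $y=hx$ satisfies
$$|\ip y{u_i}|,\ |\ip y{u_j}|\le K^{2E/3-1}|y| .$$
Since any $n$ of the $u_l$ form a basis, there are $n-2$ further indices $l$ with $|\ip y{u_l}|\gg|y|$. Fix such indices. For them, $|\ip y{r_{ijl}}|\asymp|y|$ and $p_{ijl}(y)\in[-K^{E-1},K^{E-1}]^2$. Call the state \emph{stuck} if all $n-2$ of these points lie in $W_E$.

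We first bound the number of vectors $y$ with $|y|\le Y^2$ that come from stuck states. The vectors $u_i$, $u_j$ and the $n-2$ vectors $r_{ijl}$ form a basis, and $|b|>1/K$ on $W_E$. So the indices and the $Y^{-5}$-cells of the points $p_{ijl}(y)$ determine $y/\ip y{u_j}$, a vector of length $O(K)$, to within $O(K^2Y^{-5})$. Two vectors with the same data have $|\ip y{y'}|\ll Y^4K^3Y^{-5}=o(1)$. By \eqref{sep} they agree up to sign. The number of stuck vectors is therefore $O(Y^{\eps/4})$.

If a state is not stuck, then for some $l$ a bounded word of length $O(\log^2K)$ takes $p_{ijl}(y)$ to a point with $|b|\le1/K$. Here $b\ne0$ by \eqref{sep}. We can then append $F_k$, for $\gg K^{E/2}$ values of $k$, so that both coordinates are at most $K^{E/2-1}$. This gives $\gg K^{E/2}$ new states extending $h$, whose vectors have length $O(|y|\log^2K)$.

To start, choose $l$ with $|\ip x{u_l}|\gg Y$. The point $p_{1j_0l}(x)$ has non-zero coordinates of size $O(Y^{-\eps})$. There are $\gg Y^\eps/K$ values of $k$ for which $F_k$ takes it into $[-1/K,1/K]^2$, and all have $|k|\gg Y^\eps$. These give at least $Y^{\eps/2}$ states, with vectors of length $O(Y)$.

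Now repeatedly discard the stuck states and replace each of the others by its extensions. The words in each generation are distinct, so by \eqref{nocoll} their vectors are distinct up to sign. Hence at most half of the states are stuck, and each round multiplies the number of states by $\gg K^{E/2}$. After a bounded number of rounds we have more than $Y^{5n}$ vectors in $\Delta$, all of length at most $Y^2$.

By \eqref{sep}, such vectors are $\gg Y^{-2}$ apart, so there are only $O(Y^{4n})$ of them. This contradiction proves Proposition \ref{trans}. \qed

\section*{The seven groups}

Let $\Gamma$ be one of the seven groups, with $T=T_v^{\pm1}$. By \cite{bt}, $\pm\Gamma/\pm I$ is isomorphic to the Fuchsian triangle group $\pi$ of type $(m,\infty,\infty)$, with standard generators $R,T,U$. Fix a point $o$ of the hyperbolic plane, and write $\sigma_1\ge\sigma_2$ for the top two singular values. Filip (\cite{filip}) proves the following for these seven groups.
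\begin{itemize}
\item[(i)] There are $c,C>0$ with $\log(\sigma_1/\sigma_2)(\gamma)\ge c\,{\rm dist}(o,\gamma o)-C$ for all $\gamma\in\Gamma$.
\item[(ii)] There is a continuous equivariant map $\xi:S^1\to\PP(V)$ such that $\xi(s)$ and $\xi(s')$ are not orthogonal for $s\ne s'$.
\end{itemize}
The cusp monodromies are quasi-unipotent, so $\log\sigma_1(\gamma)\ll1+{\rm dist}(o,\gamma o)$. Thus (i) gives $\sigma_2\ll\sigma_1^{1-\eps}$ for some $\eps>0$.

Suppose that $\gamma_jo\to s^+$ and $\gamma_j^{-1}o\to s^-$ in $S^1$. By (i), any limit $P$ of $\gamma_j/\|\gamma_j\|$ has rank one. By equivariance, and because $\xi(S^1)$ spans $V$, its image is $\xi(s^+)$. The same argument for the inverses shows that its kernel is $\xi(s^-)^\perp$. In particular $\RR v\in\xi(S^1)$, so $\Lambda=\xi(S^1)$. By (ii), $\Lambda\ne\PP(V)$.

We check that $\Gamma$ is encircling, taking the lines in (a) to be the images of the cusps. Let $y\ne0$. Then $y^\perp$ contains some $\xi(s)$. Otherwise we could lift $\xi$ continuously to $\{x:\ip yx=1\}$. The function $\ip{\xi(s)}{\xi(s')}$ would then be antisymmetric and nowhere zero on the connected set $\{s\ne s'\}$, which is impossible.

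Suppose $s$ is a cusp. It is fixed by a unipotent $\gamma\in\Gamma$, and $\gamma^j=j^aP+O(j^{a-1})$ for some $a\ge1$, where $P$ has image $\xi(s)$. If $y\in\xi(s)$ we are in case (a). If not, the vectors $\gamma^jx$, with $x\in\Gamma v\setminus\ker P$, satisfy (c).

Otherwise $s$ is a conical limit point. There are then $\gamma_j$ with $\gamma_jo\to s$, $\gamma_j^{-1}o\to s^-$ and $\gamma_j^{-1}s\to s'\ne s^-$. Take unit vectors $y_j\in\xi(\gamma_j^{-1}s)$, and $x\in\Gamma v$ outside $\xi(s^-)^\perp$. By (ii), both $\gamma_jy_j$ and $\gamma_jx$ have length $\asymp\sigma_1(\gamma_j)$. The angle between their lines is therefore $O(\sigma_2/\sigma_1)$, and so
$$|\ip y{\gamma_jx}|\ll\sigma_2(\gamma_j)\ll|\gamma_jx|^{1-\eps}.$$
If $y\notin\xi(s)$, this gives (c). If $y\in\xi(s)$, then $|\gamma_j^{-1}y|\asymp1/\sigma_1(\gamma_j)$, which gives (b).

Theorem \ref{general} now applies, and it remains to find $\hat\Gamma$. This group acts on $S^1$ through $\xi$, with kernel $\pm I$. It preserves orientation, because the cyclic order of three points of $\Lambda$ is detected by the sign of $\ip xy\ip yz\ip zx$. A finite extension of $\pi$ acting on the circle is a convergence group. So by Gabai and Casson--Jungreis (\cite{gabai,cj}), $\hat\Gamma/\pm I$ is topologically conjugate to a Fuchsian lattice $\hat\pi$.

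No non-trivial power of $T$ is conjugate to a power of $\pm U$. So $\hat\pi$ has at least two cusps, and $-\chi(\hat\pi)\ge\frac12$. Since $-\chi(\pi)=1-1/m$, the index $[\hat\pi:\pi]$ is $1$, unless $m=\infty$ and $\hat\pi$ has type $(2,\infty,\infty)$. In that event $\pi$ is normal of index $2$, and two of its three cusps are interchanged. Then $R$ is conjugate to $\pm T^{\pm1}$ or $\pm U^{\pm1}$, so it has a single eigenvalue. This leaves only $(\frac12,\frac12,\frac12,\frac12)$, for which we exhibit the extension below. That will complete the proof of Theorem \ref{main}.

\section*{Case $(\frac12,\dots,\frac12)$, $n\ge4$ even}

Give $\ZZ^n$ the form $\ip xy=2\sum_i(-1)^ix_iy_{n+1-i}$. Let $S$ be the matrix with ones just above the diagonal, and let $J$ be the matrix with all entries $1$. Put
$$U=(I+S)(I-S)^{-1},\qquad B=U^{\top},\qquad D={\rm diag}(1,-1,\dots,1,-1),$$
and $v=(1,\dots,1)^\top$. So $U$ is upper unitriangular with all entries above the diagonal equal to $2$. The matrices $U,B$ are symplectic, $D$ reverses the sign of the form, and
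$$U+B=2J,\qquad DUD=U^{-1},\qquad DBD=B^{-1},\qquad JU^{-1}=JD .$$
Hence $T=T_v=I-2JD$ satisfies $TU=-B$, and $\Gamma_n=\langle T,U\rangle$.

If $\iota$ reverses the order of the coordinates, then $\iota D$ is symplectic, has square $-I$, and normalises $\pm\Gamma_n$. It is not in $\pm\Gamma_n$, whose elements are congruent to $I$ modulo $2$. This is the extension promised above.

The involution $\Theta=UD$ sends $v$ to $-v$ and inverts $T$. Let $\Sigma=\pm\langle T,\Theta\rangle$. We have $T^kD=D-2kJ$ and $T^k\Theta D=U-2kJ$. So, up to sign, the matrices $sD$ with $s\in\Sigma\setminus\{\pm I\}$ are the \emph{letters}
$$U+2kJ,\quad B+2kJ\quad(k\ge0),\qquad 2kJ\pm D\quad(k\ge1).$$
All entries of these matrices are non-negative, and no non-empty product of them is diagonal. Therefore $\langle\Sigma,D\rangle/\pm I$ is the free product of the three groups of order $2$ generated by $T\Theta$, $\Theta$ and $D$. In particular $\Gamma_n$ is free on $T$ and $U$.

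It also follows that $\Gamma_nv\subset\pm C\cup\pm DC$, where $C$ is the closed positive orthant. So $\Lambda\ne\PP(V)$, and $\Gamma_n$ is thin.

We show that $\Gamma_n$ is encircling, with the lines spanned by $v,e_1,e_n$. Conditions (a)--(c) are unaffected by using $\langle\Sigma,D\rangle$ in place of $\Gamma_n$, since $D$ normalises $\pm\Gamma_n$, preserves the lines of $e_1,e_n$, and has $Dv=B^{-1}v$. Let $\ell=\ip y\cdot$. Replacing $y$ by $Dy$ if necessary, assume $\ell(e_1)\ell(e_n)\le0$.

The sequence
$$e_1,\quad 2v-e_n,\quad 2v+e_1,\quad 4v-e_n,\quad 4v+e_1,\quad\dots$$
converges to the ray of $v$. Its consecutive terms form the pairs $\{Ze_1,Ze_n\}$ for the letters $Z=U,\ 2J+D,\ U+2J,\ 4J+D,\dots$. There is a second such sequence starting at $e_n$, with $B,-D$ in place of $U,D$. So if $\ell(v)\ne0$, then $\ell(Ze_1)\ell(Ze_n)\le0$ for some letter $Z$.

Repeat this with $\ell\circ Z$. If the process stops, then $\ell(\gamma v)=0$ for some $\gamma$. In that case either (a) holds, or (c) holds for the vectors $\gamma T^je$, with $e=Uv$. Otherwise we obtain letters $Z_1,Z_2,\dots$ such that $\ker\ell$ meets each cone $Z_1\cdots Z_jC$ in a non-zero vector.

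Suppose the letters are eventually all $U$. The cones then shrink to a ray spanned by some $\gamma e_1$, so $\ell(\gamma e_1)=0$. Either (a) holds, or (c) holds for $\gamma U^jv$. The case of $B$ is symmetric.

In the remaining case, cut the sequence into blocks of the forms $Z$ with $Z\ne U,B$; $U^jZ$ with $Z\ne U$; and $B^jZ$ with $Z\ne B$. Here $j\geq1$. Each block $P$ has strictly positive entries. The diameter of $PC$ in the Hilbert metric is $O(1/k)$, where $k$ is the parameter of $Z$, because $Z=2kJ+O(1)$.

The diameter is also $O(1/j)$. Indeed, $(U^j)_{il}\asymp j^{l-i}$ for $l\ge i$, and each entry in the last row of a letter $Z\ne U$ is at least a third of its largest entry. So
$$(U^jZ)_{il}=(U^j)_{in}Z_{nl}\,(1+O(1/j)),$$
and symmetrically for $B$.

By Birkhoff's theorem (\cite{birkhoff}), $P$ contracts the Hilbert metric by the factor $\tanh(\frac14{\rm diam}\,PC)<1$. We have $\|P\|\ll(j+1)^n(k+1)$, and only finitely many blocks have norm below any given bound. So this factor and the diameter are respectively at most $\|P\|^{-\eps}$ and $O(\|P\|^{-\eps})$, for a fixed $\eps>0$.

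If $\gamma_s$ is the product of the first $s$ blocks, the cone $\gamma_sC$ therefore has diameter $O(\|\gamma_s\|^{-\eps})$. Hence $|\ell(\gamma_sv)|\ll|\gamma_sv|^{1-\eps}$, and the cones shrink to a ray. If $\pm y$ is not on this ray, we have (c). If it is, then $\pm\gamma_s^{-1}y\in C$. Each block multiplies the coordinate sum of a vector in $C$ by at least $n$, so $\gamma_s^{-1}y\to0$, and we have (b).

Theorem \ref{alln} now follows from Theorem \ref{general}.

\section{Logic behind the choice of shears}

If an axis $x$ is nearly orthogonal to $v$, then the vectors $T_v^kx$ form a long arithmetic progression. One of them is nearly orthogonal to any other given axis, so near-orthogonality can be passed along indefinitely. Each step loses a constant factor, however. Lemma \ref{gain} more than repays this loss for most starting points, because $\sum1/k$ diverges. The difficulty is that we are handed one particular point.

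We therefore work with three transvections at a time. They act on a plane preserving area, so folding turns a subset of a line of dimension $\alpha$ into a planar set of dimension $2\alpha$. Projecting it back loses less than half of this, which is why the exceptional set must have dimension zero. Discreteness keeps our progression and its descendants spread out, and so they cannot all be exceptional.

The argument gives no bound on the index of the lattices that arise. It also uses the integrality of $\Gamma$, so it does not cover Filip's groups with non-integral parameters. On the other hand, the proof that the seven groups are encircling applies in any even degree to an integral Zariski dense representation of a Fuchsian lattice with a transvection, quasi-unipotent cusps, and properties (i) and (ii). We have not verified these properties for the Dwork family in degrees above $4$.

\begin{thebibliography}{99}

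\bibitem{bdnthin} J.~Bajpai, D.~Dona, M.~Nitsche, \emph{Thin monodromy in ${\rm Sp}(4)$ and ${\rm Sp}(6)$}, arXiv:2112.12111.

\bibitem{bdn} J.~Bajpai, D.~Dona, M.~Nitsche, \emph{Arithmetic monodromy in ${\rm Sp}(2n)$}, arXiv:2209.07402.

\bibitem{bms} H.~Bass, J.~Milnor, J.-P.~Serre, \emph{Solution of the congruence subgroup problem for ${\rm SL}_n$ and ${\rm Sp}_{2n}$}, Publ. Math. IH\'ES 33 (1967).

\bibitem{behe} T.~B\'enard, W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint (2024).

\bibitem{bm} Y.~Benoist, S.~Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020).

\bibitem{bh} F.~Beukers, G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem{birkhoff} G.~Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).

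\bibitem{bflm} J.~Bourgain, A.~Furman, E.~Lindenstrauss, S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).

\bibitem{bt} C.~Brav, H.~Thomas, \emph{Thin monodromy in ${\rm Sp}(4)$}, Compos. Math. 150 (2014).

\bibitem{ct} R.~Canary, K.~Tsouvalas, \emph{Topological restrictions on Anosov representations}, arXiv:1904.02002.

\bibitem{cj} A.~Casson, D.~Jungreis, \emph{Convergence groups and Seifert fibered $3$-manifolds}, Invent. Math. 118 (1994).

\bibitem{ekl} M.~Einsiedler, A.~Katok, E.~Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006).

\bibitem{filip} S.~Filip, \emph{Uniformization of some weight $3$ variations of Hodge structure, the Anosov property, and Lyapunov exponents}, arXiv:2110.07533.

\bibitem{ff} S.~Filip, C.~Fougeron, \emph{A cyclotomic family of thin hypergeometric monodromy groups in ${\rm Sp}_4(\RR)$}, arXiv:2106.09181.

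\bibitem{gabai} D.~Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136 (1992).

\bibitem{gm} T.~Gelander, C.~Meiri, \emph{Maximal subgroups of ${\rm SL}(n,\ZZ)$}, Transform. Groups 21 (2016).

\bibitem{hs} M.~Hochman, P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem{kaufman} R.~Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968).

\bibitem{ms} G.~Margulis, G.~Soifer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra 69 (1981).

\bibitem{mvw} C.~Matthews, L.~Vaserstein, B.~Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. 48 (1984).

\bibitem{mv} H.~Montgomery, R.~Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. 8 (1974).

\bibitem{oh} H.~Oh, \emph{Discrete subgroups generated by lattices in opposite horospherical subgroups}, J. Algebra 203 (1998).

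\bibitem{rag} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{rttw} J.~M.~Riestenberg, D.~Taha, S.~Trettel, A.~Wienhard, \emph{Resolving thinness of degree-six symplectic hypergeometric monodromy groups}, arXiv:2605.25935.

\bibitem{sarnak} P.~Sarnak, \emph{Notes on thin matrix groups}, in Thin groups and superstrong approximation, MSRI Publ. 61 (2014).

\bibitem{shimizu} H.~Shimizu, \emph{On discontinuous groups operating on the product of the upper half planes}, Ann. of Math. 77 (1963).

\bibitem{singh} S.~Singh, \emph{Arithmeticity of four hypergeometric monodromy groups associated to Calabi--Yau threefolds}, Int. Math. Res. Not. (2015).

\bibitem{sv} S.~Singh, T.~N.~Venkataramana, \emph{Arithmeticity of certain symplectic hypergeometric groups}, Duke Math. J. 163 (2014).

\end{thebibliography}

\end{document}
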